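\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H^1}
\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathbb D}
\newcommand{\na}{\nabla}
\newcommand{\ep}{\epsilon}
\newcommand{\res}{\,\llcorner\,}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Rectifiability without ellipticity]{Rectifiability for planar monotone equations and differential inclusions without ellipticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{differential inclusions, entropies, rectifiability, removable sets, hodograph transformation}

\begin{abstract}
Let $G:\R^2\to\R^2$ be continuous and strictly monotone, and let $u$ be a Lipschitz function for which $\dv G(\na u)$ is a measure. No smoothness, ellipticity or variational structure is assumed. We show that $\na u$ has the structure found by De Lellis and Otto for the Eikonal equation. The set where the measure has positive upper one-dimensional density is rectifiable, $\na u$ has strong traces on it, and $\na u$ has vanishing mean oscillation at $\HH$-almost every other point. We also prove a quantitative statement: the dyadic squares on which $u$ is not close to a one-dimensional function have finite total side length.

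As consequences, the theorem of David and Mattila on the removability of purely unrectifiable sets, and the Lipschitz form of the uniform rectifiability theorem of Mattila, Melnikov and Verdera, hold for every such $G$. The results apply to differential inclusions into any compact connected set of $2\times2$ matrices without rank-$1$ connections, when one row is curl free and the curl of the other is a measure. The proof rests on a linear differential inequality, in the variable $p$, for the integrated number of components of the superlevel sets of $u(x)-p\cdot x$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G:\R^2\to\R^2$ be continuous and \emph{strictly monotone}, that is,
\begin{equation}\label{mono}
(G(p)-G(q))\cdot(p-q)>0\quad\text{for all }p\ne q .
\end{equation}
These are our only assumptions on $G$. We study locally Lipschitz functions $u$ on an open set $\Omega\subset\R^2$ for which
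\begin{equation}\label{eq}
\nu:=-\dv G(\na u)\quad\text{is a signed Radon measure in }\Omega .
\end{equation}

This setting comes from differential inclusions. \v Sver\'ak \cite{Sv} observed that if $K\subset M^{2\times2}$ is connected and has no rank-$1$ connections, then $\det(X-Y)$ has one sign for distinct $X,Y\in K$. After a rotation, one row is therefore a strictly monotone function of the other. He proved regularity for $DF\in K$ under an additional ellipticity condition. Lorent and Peng \cite{LP} found that solutions of the Eikonal equation whose two Jin--Kohn entropy productions vanish give rise to such an inclusion, into a curve $K$ which is nowhere elliptic, and they proved regularity for these solutions. Their paper points to two further goals. One is a regularity theory for general non-elliptic sets without rank-$1$ connections. The other is to obtain, from the two Jin--Kohn productions alone, the structure theory of De Lellis and Otto \cite{DO} for solutions whose entropy productions are measures.

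There has been substantial progress on each. For the homogeneous problem, the curve of \cite{LP} was treated in \cite{LLP}, and Lacombe and Lamy \cite{LL} showed that solutions of $\dv G(\na u)=0$ can have point singularities. Lamy and Tione \cite{LT} proved, for every $G$, that the singular set has zero length. For the Eikonal equation, Tan, Wang and Wu \cite{TWW} showed that the two productions control all the others, and that they are concentrated on the jump set. The question which joins the two goals is whether the absence of rank-$1$ connections by itself forces a rectifiable jump set when there is a measure on the right hand side.

Already for $G(p)=p$ an affirmative answer contains a deep result.

\begin{thm}[\cite{DM}]\label{TDM}
A compact purely unrectifiable set $E\subset\R^2$ with $\HH(E)<\infty$ is removable for Lipschitz harmonic functions.
\end{thm}

David \cite{D} proved the corresponding statement for bounded analytic functions, which was Vitushkin's conjecture, and Nazarov, Tolsa and Volberg \cite{NTV} extended Theorem \ref{TDM} to higher dimensions. These proofs use linear singular integrals. The structure theorems of \cite{DO,DOW}, on the other hand, use the transport equations provided by a large family of entropies. A general $G$ can be elliptic in some places and hyperbolic along rough curves in others, and neither tool is at hand. Our main result is that the conclusion holds nevertheless.

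\begin{thm}\label{T1}
Let $u$ be locally Lipschitz in $\Omega$ and satisfy \eqref{eq}. Then the set
\[
J:=\Big\{x\in\Omega:\ \limsup_{r\to0}\frac{|\nu|(B_r(x))}{r}>0\Big\}
\]
is countably $\HH$-rectifiable, and the following hold.
\begin{enumerate}[(i)]
\item For $\HH$-a.e.\ $x\in J$ there are $e\in\mathbb S^1$ and $p^+\neq p^-$, with $p^+-p^-$ parallel to $e$, such that
\[
\lim_{r\to0}\frac1{r^2}\int_{B_r(x)\cap\{\pm(y-x)\cdot e>0\}}|\na u(y)-p^\pm|\,dy=0 .
\]
Moreover $\nu\res J=(G(p^-)-G(p^+))\cdot e\ \HH\res J$.
\item For $\HH$-a.e.\ $x\in\Omega\setminus J$,
\[
\lim_{r\to0}\ \inf_{p\in\R^2}\frac1{r^2}\int_{B_r(x)}|\na u-p|\,dy=0 .
\]
\end{enumerate}
\end{thm}

If the product in \eqref{mono} vanishes for some $p\ne q$, a simple laminate violates (ii). The Lipschitz bound is also essential, as the logarithmic potential of length measure on the four corner Cantor set shows. In general $\na u\notin BV$, and $\nu$ need not be concentrated on $J$; both phenomena occur for the Laplacian.

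\begin{cor}\label{C1}
Let $E\subset\Omega$ be relatively closed, purely unrectifiable and of locally finite $\HH$ measure. If $u$ is locally Lipschitz in $\Omega$ and $\dv G(\na u)=0$ in $\Omega\setminus E$, then $\dv G(\na u)=0$ in $\Omega$.
\end{cor}

Theorem \ref{T1} rests on a quantitative estimate. We call a continuous function $f$ \emph{one-dimensional} if $\partial_\tau f$ is constant for some $\tau\in\mathbb S^1$, so that $f(x)=a\cdot x+g(x\cdot e)$ with $e\perp\tau$. For a square $Q$ of side $\ell(Q)$ let
\[
\beta_u(Q):=\inf\Big\{\frac{\|u-f\|_{L^\infty(3Q)}}{\ell(Q)}:\ f\text{ one-dimensional}\Big\}.
\]

\begin{thm}\label{T2}
Let $Q_0$ be a square, and let $u$ be $L$-Lipschitz and satisfy \eqref{eq} in the interior $\Omega$ of $3Q_0$. For every $\delta>0$,
\[
\sum_{\substack{Q\subset Q_0\text{ dyadic}\\ \beta_u(Q)\ge\delta}}\ell(Q)\le C(G,L,\delta)\,\big(\ell(Q_0)+\nu^-(\Omega)\big).
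\]
\end{thm}

For the Laplacian, the following consequence is contained in the theorem of Mattila, Melnikov and Verdera \cite{MMV}.

\begin{cor}\label{C2}
Let $u$ be Lipschitz on $\R^2$ and suppose that $-\dv G(\na u)$ is a nonnegative Ahlfors $1$-regular measure. Then its support is uniformly rectifiable.
\end{cor}

\subsection{Differential inclusions}
In the language of \cite{Sv,LP} the result reads as follows.

\begin{thm}\label{T3}
Let $K\subset M^{2\times2}$ be compact, connected and without rank-$1$ connections. Let $M:\Omega\to K$ be measurable, with rows $M_1,M_2$. Suppose that $\curl M_1=0$ and that $\curl M_2$ is a Radon measure. Then the set $J$ where $|\curl M_2|$ has positive upper one-dimensional density is countably $\HH$-rectifiable. The field $M$ has distinct strong one-sided traces at $\HH$-a.e.\ point of $J$, and vanishing mean oscillation at $\HH$-a.e.\ point outside $J$.
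\end{thm}

A hyperbolic example is a bounded weak solution of $v_t+a(v)_x=0$ for which a single entropy production $\eta(v)_t+q(v)_x$ is a measure, where $a$ and $\eta$ are merely $C^1$ and strictly convex and $q'=\eta'a'$. The rows are $(v,-a(v))$ and $(\eta(v),-q(v))$. Thus one argument gives both Theorem \ref{TDM} and the rectifiability of shocks.

We have not been able to treat the case in which both rows have a measure as their curl. For this reason Theorem \ref{T3} does not contain the results of \cite{D}, or those of \cite{DO,TWW} on the Eikonal equation. The curl free row supplies the function whose level sets we count.

\section{Sketch of the proof}

Suppose for the moment that $G$ and $u$ are smooth. A nondegenerate critical point $x(p)$ of $u(x)-p\cdot x$ has a critical value $\varphi(p)$, which is a branch of the Legendre transform. The hodograph transformation gives $\LL\varphi=\nu/\det D^2u$, where $\LL$ is a linear operator in $p$ that depends only on $G$.

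\emph{Step 1. The hodograph inequality.} Let $S(p)$ be the integral in $t$ of the number of components of $\{u-p\cdot x>t\}$. It is the sum of the values at local maxima, minus the sum of the values at those saddles where two components merge. The list of these saddles changes with $p$, but each change produces a concave kink in $S$. Hence $\LL S\le(\na u)_\#\nu^+$. We test this against subsolutions of the adjoint equation, which take the place of entropies. They can be constructed with bounds that do not involve ellipticity constants.

\emph{Step 2. Packing.} A Lipschitz function on $\R^2$ which is not one-dimensional has, after subtraction of a linear function, a peak, a pit or a mountain pass that survives uniform perturbations. Each such feature at scale $r$ contributes an amount comparable to $r$ to $S$, or to its analogue for sublevel sets. This gives Theorem \ref{T2}.

\emph{Step 3. Uniqueness of the jump.} By Step 2, typical blow-ups are one-dimensional. The jump could still drift from scale to scale, or disappear and return. The hodograph inequality shows that the mean of an adjoint subsolution over the segment $[p^-,p^+]$ cannot decrease on passing to smaller scales. These means distinguish segments, so two different jumps cannot both recur.

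The integrated number of components of level sets goes back to Kronrod \cite{Kr}; see \cite{PS,PPS} for $L^2$ estimates in terms of the Laplacian and for the relation with persistence. Its positivity plays the role that the positivity of Menger curvature plays in \cite{MV,MMV}. The passage from a classification of blow-ups to rectifiability follows the general plan of \cite{DO,DOW}.

\section{Background}

We write $B_r=B_r(0)$ and $u_{x,r}(y)=(u(x+ry)-u(x))/r$. A \emph{blow-up} of $u$ at $x$ is a locally uniform limit of $u_{x,r_j}$ with $r_j\to0$. The set of blow-ups at $x$ is closed and invariant under $f\mapsto f_{0,r}$. We write $f^s$ for the mollification of $f$ at scale $s$ by a nonnegative radial kernel, and we fix the approximations
\[
G_n(p):=G^{1/n}(p)+p/n .
\]
They are smooth, the symmetric part of $DG_n$ is positive definite, and $G_n\to G$ locally uniformly. We set $\nu[f]=-\dv G(\na f)$ and $\nu_n[f]=-\dv G_n(\na f)$. Replacing $u$ by $-u$ and $G(p)$ by $-G(-p)$ changes the sign of $\nu$.

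\begin{lem}\label{Lcomp}
Let $u_k$ be uniformly Lipschitz and converge locally uniformly to $u$. Suppose that the $\nu[u_k]$ are measures whose negative parts are locally uniformly bounded. Then $\na u_k\to\na u$ in $L^1_{loc}$, and $\nu[u_k]\rightharpoonup\nu[u]$ as measures.
\end{lem}

\begin{proof}
For a test function $\zeta\ge0$ the numbers $\int\zeta\,d\nu[u_k]$ are bounded, so $|\nu[u_k]|$ is locally uniformly bounded. Testing with $\zeta(u_k-u)$ gives $\int\zeta\, G(\na u_k)\cdot\na(u_k-u)\to0$. By weak convergence the same holds with $G(\na u)$ in place of $G(\na u_k)$. Subtract and use \eqref{mono}.
\end{proof}

The next lemma is a form of the Yosida approximation. It is proved in the Appendix.

\begin{lem}\label{Lapp}
Let $u$ be $L$-Lipschitz and satisfy \eqref{eq} in an open square $\Omega$. There are smooth $L$-Lipschitz functions $u_n$, converging uniformly to $u$, such that
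\[
\limsup_{n\to\infty}\int\zeta\,\nu_n[u_n]^-dx\le\int\zeta\,d\nu^-\quad\text{for all }0\le\zeta\in C_c^\infty(\Omega).
\]
\end{lem}

We use two gluing operations. In both, $n$ is fixed and the integrals are over a fixed compact set.

(G1) \emph{Rounding edges.} If $v$ is continuous and piecewise affine, with finitely many polygonal pieces, then
\[
\limsup_{s\to0}\int\nu_n[v^s]^-dx\le\sum_{\text{convex edges}}(\text{length})\cdot|\text{jump of }G_n(\na v)| .
\]
Indeed, near an edge and away from the vertices, $v^s$ is one-dimensional and either concave or convex, so $\nu_n[v^s]$ has the corresponding sign. The vertices contribute $O(s)$.

(G2) \emph{Smooth minimum.} Let $f,v$ be smooth and $|\{f=v\}|=0$. This condition can be arranged by adding a small constant to $f$. Let $\eta$ be the mollification of $t\mapsto t^+$ at scale $\sigma$, and put $f\wedge v=v-\eta(v-f)$. This equals $\min(f,v)$ where $|f-v|\ge\sigma$. Its gradient is a convex combination of $\na f$ and $\na v$, and
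\[
D^2(f\wedge v)=\eta'D^2f+(1-\eta')D^2v-\eta''\,\na(v-f)\otimes\na(v-f).
\]
So $\nu_n[f\wedge v]$ is bounded below independently of $\sigma$, and
\[
\limsup_{\sigma\to0}\int\nu_n[f\wedge v]^-dx\le\int\big(\nu_n[f]^-+\nu_n[v]^-\big)dx .
\]

A \emph{chord} is a segment $c=[p,q]$ with $p\ne q$. With $e=(q-p)/|q-p|$ we define
\[
u_c(x)=\min(p\cdot x,\,q\cdot x),\qquad m(c)=(G(q)-G(p))\cdot e>0 .
\]
Then $\nu[u_c]=m(c)\HH\res e^\perp$. The measure $\rho_{n,c}=(e\cdot DG_n\,e)\,\HH\res c$ has mass $m_n(c)\to m(c)$. We denote by $\langle\chi\rangle_{n,c}$ the mean of a function $\chi$ with respect to it. For every line $\Gamma$ parallel to $e$, a change of variables gives
\begin{equation}\label{chord}
\int_\Gamma\chi(\na u_c^s)\,\nu_n[u_c^s]\,d\HH=m_n(c)\langle\chi\rangle_{n,c}.
\end{equation}

\section{The hodograph inequality}

Let $A(p)$ be the cofactor matrix of the symmetric part of $DG_n(p)$. It is positive definite and $\operatorname{tr}A=\dv G_n$. A direct calculation shows that $b:=\dv A$ is divergence free. Suppressing $n$, we define
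\[
\LL\varphi=A:D^2\varphi,\qquad \LL^*\chi=\partial_i\partial_j(A_{ij}\chi)=\dv(A\na\chi)+b\cdot\na\chi .
\]
Let $x(p)$ be a nondegenerate critical point of $f(x)-p\cdot x$ and $\varphi(p)$ the critical value. Then $\na\varphi=-x(p)$ and $D^2\varphi=-(D^2f)^{-1}$, so
\begin{equation}\label{branch}
\LL\varphi(p)=\frac{\nu_n[f]}{\det D^2f}\big(x(p)\big).
\end{equation}
Given $R>0$, we call $\chi\in C^2(\overline{B_R})$ \emph{admissible} for $G_n$ if $0\le\chi\le1$ and $\LL^*\chi\ge0$. The main result of this section is the following.

\begin{thm}\label{T4}
Let $f,U$ be smooth on $\R^2$, with $\sup|\na f|<R$ and $\sup|\na U|<R$. Suppose that $U$ is concave and one-dimensional, and that $f=U$ outside a compact subset of an open disc $B$ centred at $0$. Put
\[
T(p)=\int_\R\#\big\{\text{components of }\{f-p\cdot x>t\}\text{ contained in }\overline B\big\}\,dt .
\]
Then for every admissible $\chi$,
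\begin{equation}\label{key}
\int_{B_R}T\,\LL^*\chi\,dp+\int_B\chi(\na U)\,\nu_n[U]\,dx\le\int_B\chi(\na f)\,\nu_n[f]^+dx .
\end{equation}
\end{thm}

We first treat polynomials, using standard facts about semialgebraic sets \cite{BCR}. We write $b_0$ for the number of connected components.

\begin{lem}\label{Lpoly}
Let $P$ be a polynomial whose gradient map has finite fibres, and let $w_p=P-p\cdot x$. Let $\DD$ be a closed disc and $t_*\in\R$. Suppose that for $|p|\le R$ we have $w_p<t_*$ on $\partial\DD$, and $w_p>t_*$ at the critical points of $w_p$ in $\DD$. Then
\[
S(p):=t_*+\int_{t_*}^\infty b_0\big(\{x\in\DD:w_p(x)>t\}\big)\,dt
\]
is Lipschitz in $B_R$, and for all $0\le\phi\in C^2_c(B_R)$,
\[
\int S\,\LL^*\phi\,dp\le\int_\DD\phi(\na P)\,\nu_n[P]^+dx .
\]
\end{lem}

\begin{proof}
Denote the integrand in the definition of $S$ by $N(p,t)$. The number of critical points of $w_p$ is bounded independently of $p$. So is $N$, because each component contains a local maximum. By Hardt's triviality theorem $N$ is semialgebraic. It is a step function of $t$, so $S$ is semialgebraic too.

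\emph{Step 1. Generic slopes.} By Sard's theorem $w_p$ is a Morse function on $\DD$ for a.e.\ $p$. Two distinct branches of critical values have distinct gradients, so they agree only on a null set. Hence, outside a relatively closed semialgebraic set of dimension at most one, $w_p$ has nondegenerate critical points $x_i(p)$ with distinct values $\varphi_i(p)$. There
\[
S=t_*+\sum_i\varepsilon_i(\varphi_i-t_*),
\]
where the locally constant number $\varepsilon_i$ is $1$ at a maximum, $-1$ or $0$ at a saddle, and $0$ at a minimum. By \eqref{branch},
\begin{equation}\label{acpart}
\LL S(p)\le\sum_i\frac{\nu_n[P]^+}{|\det D^2P|}\big(x_i(p)\big).
\end{equation}

\emph{Step 2. The function $S$ is Lipschitz, and at every $p\in B_R$}
\begin{equation}\label{second}
S(p+h)+S(p-h)-2S(p)\le o(|h|).
\end{equation}
Put $w=w_p$ and $r_0=\max_\DD|x|$. Near each critical point $y$ of $w$ we have the Bochnak--\L ojasiewicz inequality \cite{BL}
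\begin{equation}\label{loj}
|w(x)-w(y)|\le C|x-y|\,|\na w(x)| .
\end{equation}
So for small $h$ and $|\theta|\le1$, each critical value of $w_{p+\theta h}$ is within $2r_0|h|$ of a critical value of $w$. At all other levels $N(p\pm h,t)=N(p,t)$. This gives $|S(p+h)-S(p)|\le C|h|$ for small $h$, with $C$ independent of $p$. Hence $S$ is Lipschitz.

Fix a critical value $t_0$ of $w$, let $Y$ be the set of critical points at this level, and fix $C_1$ large and $\ep\in(0,1)$. Consider smooth functions $\gamma$ with
\begin{equation}\label{gam}
\|\gamma\|_{C^1(\DD)}\le C_1|h|,\qquad|\gamma|\ge\ep|h|\ \text{ on }Y .
\end{equation}
For small $h$, zero is a regular value of $w-t_0-\gamma$ for all such $\gamma$. Otherwise, along a sequence $h\to0$, there are points $x$ with $w(x)-t_0=\gamma(x)$ and $\na w(x)=\na\gamma(x)$. A subsequence converges to some $y\in Y$. Then \eqref{loj} gives $\gamma(x)=o(|h|)$, which contradicts \eqref{gam}.

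Functions satisfying \eqref{gam} with prescribed signs on $Y$ form a convex set. By isotopy, $b_0(\{w-t_0>\gamma\})$ therefore depends only on $Y'=\{y\in Y:\gamma(y)<0\}$. Call it $\mathcal N(Y')$. To compute it we may take
\[
\gamma=|h|\sum_{y\in Y\setminus Y'}\psi_y-|h|\sum_{y\in Y'}\psi_y ,
\]
where the $\psi_y\ge0$ are fixed bump functions with disjoint supports and $\psi_y(y)=1$. With this choice, the union of the open sets belonging to $Y'$ and $Y\setminus Y'$ is the one belonging to $Y$, and their intersection is the one belonging to $\emptyset$. The Mayer--Vietoris sequence gives
\begin{equation}\label{mv}
\mathcal N(Y')+\mathcal N(Y\setminus Y')\le\mathcal N(Y)+\mathcal N(\emptyset).
\end{equation}
Now let $|s|\le2r_0|h|$. Unless $s$ lies in a set of measure $C\ep|h|$, the four functions $\pm(h\cdot x+s)$ and $\pm s$ satisfy \eqref{gam}. Then \eqref{mv} says that
\[
N(p+h,t_0+s)+N(p-h,t_0-s)\le N(p,t_0+s)+N(p,t_0-s).
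\]
Integrating in $s$ and summing over $t_0$ bounds the left side of \eqref{second} by $C\ep|h|$. Since $\ep$ is arbitrary, \eqref{second} follows.

\emph{Step 3.} The gradient $\na S$ is bounded and semialgebraic. On each coordinate line it is piecewise analytic, with a bounded number of intervals of monotonicity. Hence $\na S\in SBV$. At $\HH$-a.e.\ jump point the blow-up of $S$ consists of two linear pieces, and it is concave by \eqref{second}. So the singular part of $D^2S$ is negative semidefinite. The lemma follows from \eqref{acpart} and the area formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Let $k$ be a smooth convex radial function which vanishes on $2B$, has positive definite Hessian outside $2\overline B$, and satisfies $|\na k|\to\infty$ at infinity. Put
\[
F=f-k,\qquad V=U-k,\qquad V^*(p)=\max_x\,(V(x)-p\cdot x).
\]
Choose $R_0<R$ larger than $\sup|\na f|$ and $\sup|\na U|$. Let $\phi=\eta\chi$, where $\eta\ge0$ is a cutoff function supported in $B_R$ and equal to $1$ on $B_{R_0}$. Applying \eqref{branch} to $V-\ep|x|^2$ and letting $\ep\to0$, we get
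\begin{equation}\label{Vstar}
\int V^*\LL^*\phi\,dp=\int\phi(\na V)\,\nu_n[V]\,dx .
\end{equation}

The set $\overline B\cup\{|\na F|\le R\}$ is compact. Choose $t_*$ below all values of $F-p\cdot x$ on it, for $|p|\le R$. Then choose a large disc $\DD$ containing this set, such that $F-p\cdot x<t_*$ outside the interior of $\DD$ for these $p$. Let $P_j$ be polynomials converging to $F$ in $C^2(\DD)$. By adding a small multiple of $x_1^d+x_2^d$ with $d>\deg P_j$, we may assume that $\na P_j$ has finite fibres. For large $j$, Lemma \ref{Lpoly} applies to $P_j$. Let $S_j$ be the resulting function, and define $S_F$ in the same way from $F$.

If $R_0\le|p|\le R$, the critical points of $F-p\cdot x$ lie outside $2\overline B$. There $F$ agrees with the concave function $V$ and has negative definite Hessian. So there is exactly one critical point, and it is a nondegenerate maximum. For large $j$ the same is true for $P_j$, and $S_j\to V^*$ uniformly on this annulus.

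If $|p|<R_0$, the component counts for $P_j$ converge to that for $F$ at every regular level, so $\liminf S_j(p)\ge S_F(p)$. The function $V-p\cdot x$ attains its maximum at some point outside $\overline B$, because it is affine in one direction in $2B$. Thus for $t_*<t<V^*(p)$ the set $\{F-p\cdot x>t\}$ has a component which is not contained in $\overline B$. The components counted by $T(p)$ are also components of $\{F-p\cdot x>t\}$, and they occur only for $t>t_*$. Hence $S_F\ge V^*+T$.

On $B_{R_0}$ we have $\LL^*\phi=\LL^*\chi\ge0$, and outside $B_{R_0}$ we have $T=0$. Lemma \ref{Lpoly} and Fatou's lemma now give
\[
\int T\,\LL^*\chi\,dp+\int V^*\LL^*\phi\,dp\le\int\phi(\na F)\,\nu_n[F]^+dx .
\]
Subtract \eqref{Vstar}. The contributions from outside $B$ cancel, since there $F=V$ and $\nu_n[V]\ge0$. What remains is \eqref{key}.
\end{proof}

The ellipticity of $\LL$ may degenerate as $n\to\infty$. The next lemma shows that enough admissible functions survive.

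\begin{lem}\label{Lmult}
\begin{enumerate}[(a)]
\item For each disc $D\subset B_R$ there is $\kappa>0$ such that, for all large $n$, some admissible $\chi$ has $\LL^*\chi$ supported in $D$ and $\int\LL^*\chi\,dp\ge\kappa$.
\item For distinct chords $c_0,c_1\subset B_R$ there is $\kappa>0$ such that, for all large $n$, some admissible $\chi$ has $|\langle\chi\rangle_{n,c_0}-\langle\chi\rangle_{n,c_1}|\ge\kappa$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $-\LL^*\lambda=g\ge0$ in $B_R$ and $\lambda=0$ on $\partial B_R$. Then $\lambda\ge0$. The inward conormal derivative of $\lambda$ is nonnegative, and its integral over $\partial B_R$ is $\int g$. So Green's formula gives
\begin{equation}\label{green}
\int_{B_R}\lambda\,\LL\psi\le\big(\operatorname{osc}_{B_R}\psi\big)\int_{B_R}g
\end{equation}
for smooth $\psi$, and by mollification for all convex $\psi$.

(a) Let $0\le\eta\le1$ be a nonzero smooth function supported in $D$, radially nonincreasing about the centre of $D$. Put $W=\eta\dv G_n\ge0$, and solve $\LL^*\chi=W\chi$ with $\chi=1$ on $\partial B_R$. By the maximum principle $\chi$ is admissible. Taking $\lambda=1-\chi$ and $\psi=|p|^2/2$ in \eqref{green}, we find
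\[
\int W\le\int W\chi+\int(1-\chi)\dv G_n\le\Big(1+\frac{R^2}2\Big)\int\LL^*\chi .
\]
Finally $\int W\to-\int\na\eta\cdot G$, which is positive by \eqref{mono}.

(b) We may assume that $c_0\not\subset c_1$. Choose $p_0\in c_0$ and $r>0$ such that $\overline{B_{2r}(p_0)}\subset B_R\setminus c_1$, and write $D=B_r(p_0)$. Let $\theta$ be the continuous function which equals $1$ on $D$, equals $0$ outside $2D$, and solves $\LL^*\theta=0$ in between. The distribution $\LL^*\theta$ is a positive measure on $\partial(2D)$ minus a positive measure on $\partial D$. Both have the same mass $\mathcal E$. Since $\dv b=0$, we have $\mathcal E=\int A\na\theta\cdot\na\theta$. Testing with $|p-p_0|^2/2$ gives
\[
\tfrac32r^2\mathcal E=\int\theta\dv G_n\le\int_{2D}\dv G_n\le C .
\]
Here and below $C$ is independent of $n$.

Compose $\theta$ with a fixed smooth map $[0,1]\to[0,1]$ that is $0$ near $0$ and $1$ near $1$. The result $\tilde\theta$ is smooth, and $\int|\LL^*\tilde\theta|\le C\mathcal E\le C$. Solve
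\[
-\LL^*\lambda_1=(\LL^*\tilde\theta)^-,\qquad-\LL^*\lambda_2=(\LL^*\tilde\theta)^+
\]
in $B_R$ with zero boundary values. Then $\lambda_i\in C^2(\overline{B_R})$, $\lambda_i\ge0$ and $\lambda_1-\lambda_2=\tilde\theta$. If $\tau$ is a unit normal to $c_0$, the convex function $\psi=(\tau\cdot(p-p_0))^+$ satisfies $\LL\psi\ge\rho_{n,c_0}$. By \eqref{green}, $\int\lambda_1\,d\rho_{n,c_0}\le C$. Also $\rho_{n,c_0}(D)\to m(c_0\cap\overline D)>0$. So there are $N,\kappa'>0$ such that, for all large $n$,
\[
\rho_{n,c_0}\big(D\cap\{\lambda_1\le N/2\}\big)\ge\kappa' .
\]
Let $k:[0,\infty)\to[0,1]$ be smooth, concave and nondecreasing, with $k(t)=t$ for $t\le1/2$. The functions $\chi_i=1-k(\lambda_i/N)$ are admissible. The difference $\chi_2-\chi_1$ is nonnegative, vanishes on $c_1$, and equals $1/N$ on $D\cap\{\lambda_1\le N/2\}$. Therefore
\[
\langle\chi_2-\chi_1\rangle_{n,c_0}-\langle\chi_2-\chi_1\rangle_{n,c_1}\ge\frac{\kappa'}{N\,m_n(c_0)},
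\]
and one of $\chi_1,\chi_2$ has the required property.
\end{proof}

\section{Proof of Theorem \ref{T2}}

Let $w$ be continuous and $h>0$. A \emph{peak} of $w$ of depth $h$ is a bounded open set $O$ with $\sup_Ow>\max_{\partial O}w+h$. A \emph{pit} is a peak of $-w$. A \emph{pass} of depth $h$ is a pair of polygonal paths $\alpha,\gamma$ with odd intersection number such that
\[
w>\max_\gamma w+h\ \text{ at both ends of }\alpha,\qquad w<\min_\alpha w-h\ \text{ at both ends of }\gamma .
\]
The ends of each path avoid the other path, so the parity of the intersection number is well defined. We call peaks, pits and passes \emph{features}. They persist under small uniform perturbations of $w$.

The next lemma is a Lipschitz version of the cylinder theorem of Hartman and Nirenberg \cite{HN}. Compare Korobkov \cite{Ko} for $C^1$ functions.

\begin{lem}\label{Lcyl}
Let $f$ be Lipschitz on $\R^2$, and suppose that none of the functions $f-p\cdot x$ has a feature. Then $f$ is one-dimensional.
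\end{lem}

\begin{proof}
\emph{Step 1. Suppose that $f$ is not concave on a line $\Gamma$. Then there are infinitely many affine functions $a$ with the following property: $f=a$ on some line $Z$ transversal to $\Gamma$, and $f\ge a$ near $Z$.}

Take $\Gamma=\{x_2=0\}$. There are a compact segment in $\Gamma$ and an interval of numbers $\xi$ for which the minimum of $f-\xi x_1$ on the segment is smaller than its values at both ends. For all but countably many $\xi$ the minimizer is unique. Fix such a $\xi$; different choices will give different functions $a$. Translate the minimizer to $0$, subtract $f(0)+\xi x_1$, and shrink the segment. We obtain a segment $I$ and $\mu>0$ such that $f(0)=0$, $f=\mu$ at the ends of $I$, and $0<f<\mu$ on the rest of $I$.

Let $w_s=f-sx_2$, and let $V_s$ be the component of $\{w_s<\mu\}$ containing $0$. The set $V_s\setminus I$ is the union of the components $V_s^+$ and $V_s^-$ adjacent to the upper and lower sides of $I$. Consider the two sets
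\[
\{s\in\R:\ w_s<0\text{ somewhere in }V_s^\pm\}.
\]
They are open, and they contain all $s$ with $\pm s$ large. They are disjoint: otherwise a path in $V_s$ that crosses $I$ once and has negative values at its ends forms a pass with $I$. So some $s$ belongs to neither. We drop this $s$ from the notation. Then $w\ge0$ in $V$, and $Z=V\cap\{w=0\}$ is closed and meets $I$ only at $0$.

The set $Z$ has two properties. First, if $z^\pm\in Z\cap V^\pm$, then $0\in[z^-,z^+]$. If not, there is a linear function $l$ which is negative at both points. Since $\min_I(w+\ep l)=o(\ep)$, the segment $I$ and a path in $V$ from $z^-$ to $z^+$ crossing it once form a pass of $w+\ep l$ for small $\ep>0$.

Second, if $z\in Z$ and $\overline{B_r(z)}\subset V$, then no linear function $l$ satisfies $l(x-z)>0$ for all $x\in Z\cap\partial B_r(z)$. Otherwise $B_r(z)$ is a pit of $w+\ep l$ for small $\ep>0$.

The second property at $z=0$ shows that $Z$ contains points of $V^+$ above $\Gamma$ and points of $V^-$ below $\Gamma$. By the first, $Z$ lies in a line through $0$ transversal to $\Gamma$. By the second again, $Z$ is open in that line. So $Z$ is the whole line.

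\emph{Step 2.} Suppose that $f$ is not concave, and take $a,Z$ from Step 1. We claim that $f$ is concave on every line parallel to $Z$. If not, Step 1 gives $a'\ne a$ and a line $Z'$ crossing $Z$ at a point $z$. On $Z$ near $z$ we have $a=f\ge a'$, with equality at $z$. Hence $a=a'$ on $Z$. In the same way $a=a'$ on $Z'$, so $a=a'$, a contradiction. Now $f-a$ is Lipschitz and vanishes on $Z$, so it is bounded on each parallel line. Being concave there, it is constant there. Thus $f$ is one-dimensional.

Finally suppose that $f$ is concave. The set of $p$ for which $f-p\cdot x$ is bounded above is convex and contains all gradients of $f$. At an interior point of this set, $f-p\cdot x$ would tend to $-\infty$ and have a peak. So the set lies in a line, and $f$ is one-dimensional.
\end{proof}

Next let $f$ be smooth and constant outside a compact subset of a disc $B$. For a.e.\ $p\ne0$, the function $w=f-p\cdot x$ has finitely many critical points, all nondegenerate and with distinct values. Fix such a $p$. Each set $\{w>t\}$ has exactly one unbounded component, and the other components lie in $\overline B$. The \emph{prominence} of a local maximum $z$ is the measure of the set of $t$ for which $z$ is the highest point of a bounded component of $\{w>t\}$. If this happens for one $t$, the prominence is at least $w(z)-t$. The sum of these prominences is the quantity $T(p)$ of Theorem \ref{T4}, which we now call $T^+(p)$. Define the prominences of local minima and their sum $T^-(p)$ in the same way, using sublevel sets. Let $N_p(H)$ be the number of local extrema of prominence at least $H$.

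\begin{lem}\label{Lcount}
Suppose that each of $N$ disjoint discs contains a feature of $w$ of depth $2H$, and that the oscillation of $w$ on each disc is at most $\Lambda H$. Then $N\le C(\Lambda)(N_p(H)+1)$.
\end{lem}

\begin{proof}
A peak or pit of depth $2H$ contains a local extremum of prominence at least $H$. So we may assume that all the features are passes $(\alpha_i,\gamma_i)$. Choose $s_i,t_i\in H\mathbb Z$ with
\[
s_i<\min_{\alpha_i}w\le s_i+H,\qquad t_i-H\le\max_{\gamma_i}w<t_i .
\]
Then $0<t_i-s_i\le(\Lambda+2)H$. Pass to a subfamily of size $N'\ge N/C(\Lambda)$ in which any two intervals $[s_i,t_i]$ are equal or disjoint.

Fix points $z_+,z_-$ outside $\overline B$ at which $w$ is, respectively, above and below all these intervals. At the ends of $\alpha_i$ we have $w>t_i+H$. Continue both ends within $\{w>t_i\}$ until they reach $z_+$ or a local maximum of prominence at least $H$. Likewise continue both ends of $\gamma_i$ within $\{w<s_i\}$ to $z_-$ or to a local minimum of prominence at least $H$. Put the resulting paths in general position, and call them $\hat\alpha_i\subset\{w>s_i\}$ and $\hat\gamma_i\subset\{w<t_i\}$.

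If $t_j<s_i$, then $\hat\alpha_i$ and $\hat\gamma_j$ are disjoint. If the two intervals are equal, only the original parts can meet, and the intersection number is $\delta_{ij}$ modulo $2$. So the intersection matrix over $\mathbb Z_2$ is block triangular with identity blocks on the diagonal. In particular it is invertible.

Let $X,Y\subset\mathbb Z_2^{N'}$ be the spaces of combinations of the $\hat\alpha_i$, respectively of the $\hat\gamma_i$, that have no boundary. Counting the possible endpoints, the sum of their codimensions is at most $N_p(H)+2$. Two cycles in the plane have even intersection number, so $X$ and $Y$ are orthogonal for a nondegenerate pairing. Hence $\dim X+\dim Y\le N'$, which gives $N'\le N_p(H)+2$.
\end{proof}

\subsection*{Proof of Theorem \ref{T2} completed}
By scaling we take $Q_0=[-\frac12,\frac12]^2$ and $u(0)=0$. Extend $u$ to an $L$-Lipschitz function on $\R^2$.

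The $L$-Lipschitz functions $g$ on $\R^2$ with $g(0)=0$ and $\beta_g(Q_0)\ge\delta$ form a compact set for locally uniform convergence. By Lemma \ref{Lcyl} and the persistence of features, there are $h,\Lambda>0$ and finitely many discs $D_k$, depending only on $L$ and $\delta$, with the following property. For each such $g$ there is $k$ such that, for all $p\in D_k$, the function $g-p\cdot x$ has a feature of depth $3h$ in $B_\Lambda$.

Rescaling, we assign an index $k$ to each square $Q$ with $\beta_u(Q)\ge\delta$. The squares with $\Lambda\ell(Q)>1/10$ contribute a bounded amount to the sum. It therefore suffices to estimate $\sum_{Q\in\mathcal F}\ell(Q)$, where $\mathcal F$ is a finite family of the remaining squares with the same index $k$.

Let $v$ be a fixed piecewise affine function equal to $3L+1$ on $2Q_0$ and to $-3L-1$ outside $\frac94Q_0$. Take $u_n$ from Lemma \ref{Lapp}. Set $f=u_n\wedge v^s$ in $\frac52Q_0$ and $f=v^s$ elsewhere. For large $n$, and then small $s$ and $\sigma$, the function $f$ is smooth, equals $u_n$ on $\frac32Q_0$, and is constant outside $\frac52Q_0$. Since $\int\nu_n[f]=0$, (G1) and (G2) give
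\[
\int|\nu_n[f]|\,dx=2\int\nu_n[f]^-dx\le C\big(1+\nu^-(\Omega)\big).
\]
Fix $R=R(L,\delta)$ larger than $L$ and $\sup|\na v|$, with $D_k\subset B_R$. Let $\chi$ be given by Lemma \ref{Lmult}(a) for $D_k$. Apply Theorem \ref{T4} with $U$ constant, first to $f$ and then to $-f$. In the second application use the field $-G_n(-p)$ and the function $\chi(-p)$. This gives
\begin{equation}\label{Tbound}
\int_{D_k}(T^++T^-)\,\LL^*\chi\,dp\le C\big(1+\nu^-(\Omega)\big).
\end{equation}

If $n$ is large, then for all $Q\in\mathcal F$ and $p\in D_k$ the function $f-p\cdot x$ has a feature of depth $2h\ell(Q)$ in the disc of radius $\Lambda\ell(Q)$ concentric with $Q$. Among the squares of a given side, a fixed proportion have disjoint discs. By Lemma \ref{Lcount}, for a.e.\ $p\in D_k$,
\[
\sum_{Q\in\mathcal F}\ell(Q)\le C\sum_{j\ge0}2^{-j}\big(N_p(2^{-j}h)+1\big)\le C\big(T^+(p)+T^-(p)+1\big).
\]
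Average this with respect to $\LL^*\chi\,dp$, whose mass is at least $\kappa$, and use \eqref{Tbound}. \qed

\section{Proof of Theorem \ref{T1}}

The statement is local, so we assume that $\Omega$ is a square, $u$ is $L$-Lipschitz and $|\nu|$ is finite. By Theorem \ref{T2}, for each $\delta>0$ the points that lie in infinitely many dyadic squares with $\beta_u(Q)\ge\delta$ form an $\HH$-null set. Locally uniform limits of one-dimensional functions are one-dimensional. Hence
\begin{equation}\label{oned}
\text{at $\HH$-a.e.\ point, every blow-up of $u$ is one-dimensional.}
\end{equation}
For $f(y)=a\cdot y+g(y\cdot e)$, the distribution $\nu[f]$ is the product of length measure in the direction $e^\perp$ with
\[
\sigma_f:=-\frac{d}{ds}\big(G(a+g'(s)e)\cdot e\big).
\]
By \eqref{mono}, $f$ is affine if $\sigma_f=0$ and concave if $\sigma_f\ge0$. At a point outside $J$ where \eqref{oned} holds, Lemma \ref{Lcomp} shows that all blow-ups are affine and that the gradients converge strongly. This proves (ii).

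We use the standard density estimates \cite[Theorem 2.56]{AFP}. They give $\HH\res J\ll|\nu|$, and they show that the upper density of $|\nu|$ is finite $\HH$-a.e. Also $|\nu|\ll\HH$, because $\nu$ is the divergence of a bounded field \cite{CF}. So on $J$ the two measures have the same null sets. By differentiation of measures, up to a null set $J$ is the union of two Borel sets $J^\pm$, at whose points \eqref{oned} holds and
\[
|\nu|(B_r(x))=O(r),\qquad\nu^\mp(B_r(x))=o(r).
\]
By symmetry it is enough to treat $J^+$.

At $x\in J^+$ every blow-up is concave and one-dimensional, and at least one is not affine. If $f$ is a non-affine blow-up, the closed convex hull of its gradients is a chord $c$. We have $\sigma_f(\R)=m(c)$ and $f_{0,r}\to u_c$ as $r\to\infty$. So $c$ belongs to
\[
\mathcal C(x):=\{c:\ u_c\text{ is a blow-up of $u$ at }x\}.
\]

\begin{lem}\label{Luniq}
For $|\nu|$-a.e.\ $x\in J^+$ the set $\mathcal C(x)$ has exactly one element.
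\end{lem}

\begin{proof}
Suppose not. The space of pairs of distinct chords is separable. Hence there are distinct chords $c_0,c_1\subset\overline{B_L}$ such that, for every $\delta>0$, the set
\[
E_\delta=\Big\{x\in J^+:\ \liminf_{r\to0}\|u_{x,r}-u_{c_i}\|_{L^\infty(B_3)}<\delta\ \text{ for }i=0,1\Big\}
\]
has positive $|\nu|$ measure. Put $R=L+2$. We show that for every small $\ep>0$, all sufficiently large $n$ and all $\chi$ admissible for $G_n$,
\begin{equation}\label{order}
\langle\chi\rangle_{n,c_0}\le\langle\chi\rangle_{n,c_1}+C\ep .
\end{equation}
Constants in this proof depend only on $G,L,c_0,c_1$. The roles of the two chords can be exchanged, so \eqref{order} contradicts Lemma \ref{Lmult}(b).

\emph{Step 1. Choice of squares.} Let $Q^i$ be the closed square of side $2$ centred at $0$ with a side parallel to $c_i$. Let $\phi_i$ be equal to $2\delta$ on $(1-\ep)Q^i$ and to $-2\delta$ outside $(1-\ep/2)Q^i$, and affine on each of the four trapezoids in between. Choose $\delta<\ep/8$ so small that the following two conditions hold.
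\begin{itemize}
\item For all $n$, we have $|G_n(p)-G_n(q)|\le\ep$ whenever $p,q\in B_R$ and $|p-q|\le16\delta/\ep$.
\item If $g$ is $L$-Lipschitz, $\|g-u_{c_i}\|_{L^\infty(B_3)}<\delta$, and $\nu[g]$ is a measure with $\nu[g]^-(B_3)<\delta$, then
\begin{equation}\label{mass}
\big|\,|\nu[g]|(\lambda Q^i)-2\lambda\, m(c_i)\big|<\ep\quad\text{for }\lambda\in\{1-2\ep,1\}.
\end{equation}
\end{itemize}
The second condition can be met by Lemma \ref{Lcomp}.

Rescale about a $|\nu|$-density point of $E_\delta$, at a suitable small radius. We may then assume that $\overline{B_3}\subset\Omega$ and
\[
\|u-u_{c_0}\|_{L^\infty(B_3)}<\delta,\qquad\nu^-(B_3)<\delta,\qquad|\nu|(B_3\setminus E_\delta)<\ep .
\]
Each $x\in E_\delta$ has arbitrarily small radii $r$ for which $g=u_{x,r}$ satisfies the hypotheses of \eqref{mass} with $i=1$. By the Vitali--Besicovitch theorem we can choose finitely many disjoint squares $Q_j=x_j+r_jQ^1$ of this kind, in the interior of $(1-\ep)Q^0$, that cover $E_\delta\cap(1-2\ep)Q^0$ up to $|\nu|$ measure $\ep$. By \eqref{mass},
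\[
\sum_j|\nu|(Q_j)=2m(c_0)+O(\ep),\qquad|\nu|(Q_j)=r_j\big(2m(c_1)+O(\ep)\big).
\]
Consequently
\begin{equation}\label{length}
m(c_1)\sum_jr_j=m(c_0)+O(\ep).
\end{equation}

\emph{Step 2. Gluing.} Define the piecewise affine functions
\[
v=u_{c_0}+\phi_0,\qquad v_j(x)=u(x_j)+r_j\,(u_{c_1}-\phi_1)\Big(\frac{x-x_j}{r_j}\Big).
\]
We have $v>u+\delta$ on $(1-\ep)Q^0$ and $v<u-\delta$ near $\partial Q^0$. Likewise $v_j<u-\delta r_j$ on the concentric square $(1-\ep)Q_j$, and $v_j>u+\delta r_j$ near $\partial Q_j$. Take $u_n$ from Lemma \ref{Lapp} and set
\[
f=\begin{cases}
u_n\wedge v_j^s&\text{in }Q_j,\\
u_n\wedge v^s&\text{in }Q^0\setminus\bigcup_jQ_j,\\
v^s&\text{outside }Q^0 .
\end{cases}
\]
For every large $n$, and then small $s$ and $\sigma$, this function is smooth and $|\na f|\le L+1$. It equals $U:=u_{c_0}^s-2\delta$ outside $Q^0$ and near $\partial Q^0$. On $(1-2\ep)Q_j$ it is a translate of $u_{c_1}^s$ plus a constant.

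The convex edges of $v$ and of the $v_j$ come only from $\phi_0$ and $\phi_1$. Their total length is bounded, by \eqref{length}, and the gradient jumps across them are at most $16\delta/\ep$. So (G1), (G2) and Lemma \ref{Lapp} give $\int_{Q^0}\nu_n[f]^-\le C\ep$. By the divergence theorem $\int_{Q^0}\nu_n[f]=\int_{Q^0}\nu_n[U]=2m_n(c_0)$. Hence
\begin{equation}\label{plus}
\int_{Q^0}\nu_n[f]^+dx\le2m_n(c_0)+C\ep .
\end{equation}

\emph{Step 3. Comparison.} By \eqref{chord} and \eqref{length}, for large $n$ the squares $(1-2\ep)Q_j$ carry the mass
\[
2(1-2\ep)\,m_n(c_1)\sum_jr_j=2m_n(c_0)+O(\ep)
\]
of $\nu_n[f]^+$. The mean of $\chi(\na f)$ with respect to this mass is $\langle\chi\rangle_{n,c_1}$. By \eqref{plus}, the rest of $Q^0$ carries mass $O(\ep)$. Apply Theorem \ref{T4} with $B=B_3$. Discard the nonnegative term containing $T$, and cancel the integrals over $B_3\setminus Q^0$. Since $0\le\chi\le1$, we obtain
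\[
2m_n(c_0)\langle\chi\rangle_{n,c_0}\le\int_{Q^0}\chi(\na f)\,\nu_n[f]^+dx\le2m_n(c_0)\langle\chi\rangle_{n,c_1}+C\ep .
\]
This is \eqref{order}.
\end{proof}

\begin{lem}\label{Lconv}
If $x\in J^+$ and $\mathcal C(x)=\{c\}$, then $u_{x,r}\to u_c$ as $r\to0$.
\end{lem}

\begin{proof}
Consider the $C^1$ function
\[
\Theta(r)=\frac{15}{16\,r}\int\Big(1-\frac{|y-x|^2}{r^2}\Big)_+^2d\nu(y).
\]
If $u_{x,r_j}\to f$ with $r_j\to0$, then Lemma \ref{Lcomp} gives
\begin{equation}\label{theta}
\Theta(r_j)\to\int(1-s^2)_+^{5/2}\,d\sigma_f,\qquad r_j\Theta'(r_j)\to5\int s^2(1-s^2)_+^{3/2}\,d\sigma_f .
\end{equation}
Every non-affine blow-up has chord $c$, so $\sigma_f\ge0$ has mass $0$ or $m(c)$. As $u_c$ is a blow-up, $\limsup_{r\to0}\Theta(r)=m(c)$.

Suppose that $\liminf_{r\to0}\Theta(r)<\vartheta<m(c)$ for some $\vartheta$, which is then positive. There are $r_j\to0$ with $\Theta(r_j)=\vartheta$ and $\Theta'(r_j)\le0$. By \eqref{theta}, a corresponding blow-up $f$ satisfies $\sigma_f\res(-1,1)=\vartheta\delta_0$. As $r\to0$, the functions $f_{0,r}$ converge to $u_{c'}$ for a chord $c'$ with $m(c')=\vartheta$. Then $c'\in\mathcal C(x)$ and $c'\ne c$, a contradiction.

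So $\Theta(r)\to m(c)$. By \eqref{theta}, every blow-up has $\sigma_f=m(c)\delta_0$ and chord $c$. It therefore equals $u_c$.
\end{proof}

\subsection*{Proof of Theorem \ref{T1} completed}
By Lemmas \ref{Luniq}, \ref{Lconv} and \ref{Lcomp}, at a.e.\ $x\in J^+$ the gradients of $u_{x,r}$ converge in $L^1_{loc}$ to $\na u_c$. Write $c=[p^+,p^-]$ and $e=(p^--p^+)/|p^--p^+|$. This gives the traces in (i). It also shows that $|\nu|$ has the approximate tangent line $e^\perp$ at $x$, with multiplicity $m(c)=(G(p^-)-G(p^+))\cdot e$. At $|\nu|$-density points of $J^+$ the same holds for $|\nu|\res J^+=\nu\res J^+$. A Radon measure which has an approximate tangent line with positive multiplicity almost everywhere equals that multiplicity times $\HH$ on a countably rectifiable set \cite[Theorem 2.83]{AFP}. Since $\HH\res J\ll|\nu|$, the remaining assertions follow. \qed

\section{Proofs of Theorem \ref{T3} and the corollaries}

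\begin{proof}[Proof of Theorem \ref{T3}]
By \cite{Sv}, the determinant $\det(X-Y)$ has one sign for distinct $X,Y\in K$. Changing the sign of the second row if necessary, we take it to be positive. Put $p(X)=(X_{11},X_{12})$ and $q(X)=(X_{22},-X_{21})$. Then
\[
\det(X-Y)=(p(X)-p(Y))\cdot(q(X)-q(Y)).
\]
Lemma \ref{Lext} in the Appendix gives a continuous strictly monotone $G$ on $\R^2$ with $q=G(p)$ on $K$. Locally $M_1=\na u$ for a Lipschitz function $u$, and $\curl M_2=\dv G(\na u)$. Since $M$ is a continuous function of $\na u$, the result follows from Theorem \ref{T1}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
Let $\phi$ be a test function. Cover $E\cap\operatorname{supp}\phi$ by finitely many arbitrarily small discs whose radii sum to at most $\HH(E\cap\operatorname{supp}\phi)+1$. Cut $\phi$ off near these discs, use the equation, and let the radii tend to zero. This gives
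\[
|\langle\nu[u],\phi\rangle|\le C\big(\HH(E\cap\operatorname{supp}\phi)+1\big)\|\phi\|_\infty ,
\]
where $C$ depends on a local bound for $G(\na u)$. So $\nu=\nu[u]$ is a Radon measure supported in $E$. The set $E\setminus J$ has locally finite length and $|\nu|$ has zero density on it, so $|\nu|(E\setminus J)=0$. By Theorem \ref{T1} and pure unrectifiability, $|\nu|(E\cap J)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
Let $E$ be the support of $\nu$. For $x\in E$ and $0<r<\operatorname{diam}E$, call $(x,r)$ \emph{$\ep$-good} if there is a union of lines $F$ such that, in $B_r(x)$, each of $E$ and $F$ lies within distance $\ep r$ of the other. David and Semmes \cite[Proposition II.3.18]{DS} proved that an Ahlfors regular set is uniformly rectifiable if, for every $\ep>0$, the pairs that are not $\ep$-good form a Carleson set for the measure $d\nu\,dr/r$.

For each $\ep$ there is $\delta>0$ such that $(x,r)$ is $\ep$-good whenever $u_{x,r}$ is within $\delta$ of a one-dimensional function on $B_2$. This follows by compactness. Indeed, by Lemma \ref{Lcomp} a limit measure is invariant in one direction in $B_2$, and by Ahlfors regularity the supports converge.

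If $(x,r)$ is not $\ep$-good, the dyadic square $Q\ni x$ with $2r\le\ell(Q)<4r$ therefore has $\beta_u(Q)\ge\delta/4$. The pairs associated with a given $Q$ have measure at most $C\ell(Q)$. Since $\nu^-=0$, Theorem \ref{T2} gives the Carleson condition.
\end{proof}

\section{Appendix: Some auxiliary results}

\begin{proof}[Proof of Lemma \ref{Lapp}]
Extend $u$ to an $L$-Lipschitz function on a large flat torus. Choose $0<\delta_n\to0$ with $|G_n-G|\le\delta_n^3$ on $\overline{B_L}$, and smooth $L$-Lipschitz functions $f_n$ with $|f_n-u|\le\delta_n^2$. On the torus solve
\[
u_n-\delta_n\dv G_n(\na u_n)=f_n .
\]
Comparison with constants and with translates gives the a priori bounds $|u_n|\le\max|f_n|$ and $|\na u_n|\le L$. A smooth solution then exists by the continuity method and the De Giorgi--Nash and Schauder estimates. Testing with $u_n-f_n$ gives $\|u_n-f_n\|_{L^2}^2\le C\delta_n$, so $u_n\to u$ uniformly.

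Write $g_n=\nu_n[u_n]=(f_n-u_n)/\delta_n$. For Lipschitz $\phi$ with compact support in $\Omega$,
\begin{equation}\label{test}
\int\phi\, g_n\,dx-\int\phi\,d\nu=\int\big(G_n(\na u_n)-G(\na u)\big)\cdot\na\phi\,dx .
\end{equation}
First take $\phi=\zeta(u-u_n)$. Since $(u-u_n)g_n\ge-\delta_n^3$, we get
\[
\int\zeta\,(G(\na u_n)-G(\na u))\cdot(\na u_n-\na u)\,dx\le o(1).
\]
Hence $\na u_n\to\na u$ in $L^1_{loc}(\Omega)$, and $g_n\to\nu$ in distributions.

Next take $\phi=\zeta H_n(u-u_n)$, where $H_n(t)=\min(t^+/\delta_n^2,1)$. We have $H_n(u-u_n)g_n\ge g_n^+-3\delta_n$. By monotonicity, the term containing $H_n'$ on the right of \eqref{test} is at most $C\delta_n^3/\delta_n^2$. The term containing $\na\zeta$ tends to zero. Therefore $\limsup\int\zeta g_n^+\,dx\le\int\zeta\,d\nu^+$. Subtracting $\int\zeta g_n\,dx\to\int\zeta\,d\nu$ gives the lemma.
\end{proof}

The last lemma uses Minty's change of variables and the classical proof of Kirszbraun's theorem. Related extensions are used in \cite{LT}.

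\begin{lem}\label{Lext}
Let $\Gamma\subset\R^2\times\R^2$ be compact, with $(p-p')\cdot(q-q')>0$ for distinct $(p,q),(p',q')\in\Gamma$. Then $\Gamma$ lies in the graph of a continuous strictly monotone map $G:\R^2\to\R^2$.
\end{lem}

\begin{proof}
The formula $H(p+q)=p-q$ defines a map on a compact set $Z$, and $|H(z)-H(z')|<|z-z'|$ for $z\ne z'$. Fix $x\notin Z$. Let $y$ minimize $\max_{z\in Z}|y-H(z)|/|x-z|$, and call the minimum $\lambda$. Then $y=\sum t_iH(z_i)$ is a convex combination over points $z_i$ at which the maximum is attained. If $\lambda>0$, at least two distinct points occur, and
\begin{align*}
2\lambda^2\sum_it_i|x-z_i|^2&=\sum_{i,j}t_it_j|H(z_i)-H(z_j)|^2\\
&<\sum_{i,j}t_it_j|z_i-z_j|^2\le2\sum_it_i|x-z_i|^2 .
\end{align*}
So $\lambda<1$. By Kirszbraun's theorem, $H$ has a $1$-Lipschitz extension to $\R^2$ which is constant near $x$. After a projection, its values lie in a fixed closed disc containing $H(Z)$.

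Choose countably many such extensions $H_k$, $k\ge1$, whose neighbourhoods of constancy cover $\R^2\setminus Z$, and put $\bar H=\sum2^{-k}H_k$. If a segment meets $\R^2\setminus Z$, some $H_k$ is constant on a part of it. Otherwise its ends lie in $Z$. In both cases $\bar H$ strictly decreases the distance between its ends. The map $z\mapsto p=(z+\bar H(z))/2$ is thus continuous, injective and proper, so it is a homeomorphism of $\R^2$. The field $G(p)=z-p$ has the required properties.
\end{proof}

\begin{thebibliography}{MMV}

\bibitem[AFP]{AFP} L. Ambrosio, N. Fusco, D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem[BCR]{BCR} J. Bochnak, M. Coste, M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem[BL]{BL} J. Bochnak, S. \L ojasiewicz, A converse of the Kuiper--Kuo theorem, in \emph{Proceedings of Liverpool Singularities Symposium I}, Lecture Notes in Math. 192, Springer, 1971.

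\bibitem[CF]{CF} G.-Q. Chen, H. Frid, Divergence-measure fields and hyperbolic conservation laws, \emph{Arch. Ration. Mech. Anal.} 147 (1999).

\bibitem[D]{D} G. David, Unrectifiable $1$-sets have vanishing analytic capacity, \emph{Rev. Mat. Iberoamericana} 14 (1998).

\bibitem[DM]{DM} G. David, P. Mattila, Removable sets for Lipschitz harmonic functions in the plane, \emph{Rev. Mat. Iberoamericana} 16 (2000).

\bibitem[DS]{DS} G. David, S. Semmes, \emph{Analysis of and on uniformly rectifiable sets}, American Mathematical Society, 1993.

\bibitem[DO]{DO} C. De Lellis, F. Otto, Structure of entropy solutions to the eikonal equation, \emph{J. Eur. Math. Soc.} 5 (2003).

\bibitem[DOW]{DOW} C. De Lellis, F. Otto, M. Westdickenberg, Structure of entropy solutions for multi-dimensional scalar conservation laws, \emph{Arch. Ration. Mech. Anal.} 170 (2003).

\bibitem[HN]{HN} P. Hartman, L. Nirenberg, On spherical image maps whose Jacobians do not change sign, \emph{Amer. J. Math.} 81 (1959).

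\bibitem[Ko]{Ko} M. V. Korobkov, Properties of the $C^1$-smooth functions with nowhere dense gradient range, \emph{Siberian Math. J.} 48 (2007).

\bibitem[Kr]{Kr} A. S. Kronrod, On functions of two variables, \emph{Uspekhi Mat. Nauk} 5 (1950).

\bibitem[LL]{LL} T. Lacombe, X. Lamy, On $C^1$ regularity for degenerate elliptic equations in the plane, preprint, 2024.

\bibitem[LLP]{LLP} X. Lamy, A. Lorent, G. Peng, Rigidity of a non-elliptic differential inclusion related to the Aviles--Giga conjecture, arXiv:1910.10284.

\bibitem[LT]{LT} X. Lamy, R. Tione, Hyperbolic regularization effects for degenerate elliptic equations, arXiv:2601.04753.

\bibitem[LP]{LP} A. Lorent, G. Peng, Regularity of the Eikonal equation with two vanishing entropies, arXiv:1610.00237.

\bibitem[MMV]{MMV} P. Mattila, M. Melnikov, J. Verdera, The Cauchy integral, analytic capacity, and uniform rectifiability, \emph{Ann. of Math.} 144 (1996).

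\bibitem[MV]{MV} M. Melnikov, J. Verdera, A geometric proof of the $L^2$ boundedness of the Cauchy integral on Lipschitz graphs, \emph{Internat. Math. Res. Notices} (1995).

\bibitem[NTV]{NTV} F. Nazarov, X. Tolsa, A. Volberg, The Riesz transform, rectifiability, and removability for Lipschitz harmonic functions, \emph{Publ. Mat.} 58 (2014).

\bibitem[PPS]{PPS} I. Polterovich, L. Polterovich, V. Stojisavljevi\'c, Persistence barcodes and Laplace eigenfunctions on surfaces, arXiv:1711.07577.

\bibitem[PS]{PS} L. Polterovich, M. Sodin, Nodal inequalities on surfaces, arXiv:math/0604493.

\bibitem[Sv]{Sv} V. \v Sver\'ak, On Tartar's conjecture, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 10 (1993).

\bibitem[TWW]{TWW} Z. Tan, Y. Wang, Y. Wu, Concentration of entropy productions for the planar eikonal equation, arXiv:2612.40268.

\end{thebibliography}

\end{document}
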